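\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\K{{\mathbb K}}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\OO{{\mathcal O}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\newcommand\cS{{\mathcal S}}
\newcommand\al{{\mathfrak a}}
\newcommand\bA{{\mathbf A}}
\newcommand\bB{{\mathbf B}}
\newcommand\bN{{\mathbf N}}
\newcommand\sEnd{{\mathcal E}nd}
\def\Pic{\operatorname{Pic}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
\def\Ext{\operatorname{Ext}}
\def\End{\operatorname{End}}
\def\gr{\operatorname{gr}}
\def\ord{\operatorname{ord}}
\def\td{\operatorname{td}}

\newtheorem{lmm}{Lemma}
\newtheorem{thm}{Theorem}
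\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\title{Every conical symplectic resolution carries a real variation of stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The {\bf Bezrukavnikov--Okounkov conjecture} (see \cite{ABM}) predicts that {\it the derived category of every conical symplectic resolution carries a real variation of stability conditions}. Such a variation is a family of $t$-structures indexed by the alcoves of a periodic hyperplane arrangement. The passage from an alcove to its neighbour is governed by the order of vanishing of a polynomial central charge.

A {\bf conical symplectic resolution} is a projective birational map $\pi:X\to Y$, where $Y$ is a normal affine variety over $\C$ and $X$ is smooth of dimension $2n$ with a symplectic form $\omega$. The group $\Gm$ acts compatibly on $X$ and $Y$, contracts $Y$ to a point $0$, and gives $\omega$ a weight $\ell>0$. Let $\cC\subset D^b(\operatorname{Coh}X)$ consist of the complexes supported on $\pi^{-1}(0)$. The central charge of $M\in\cC$ is the following polynomial on $\Pic X\otimes\R$:
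$$Z_M(x)=\int_X\operatorname{ch}(M)\,e^x\sqrt{\td_X}\,.$$

By an {\it arrangement} we mean a finite set of linear forms $\alpha:\Pic X\to\Z$, positive on the ample cone. Its {\it walls} are the hyperplanes $\alpha(x)=m$, $m\in\Z$, and its {\it alcoves} are the components of their complement. If two alcoves share a facet in such a wall, the one on which $\alpha$ is larger is {\it above} the other. A vector bundle $P$ is {\it rigid} if $\Ext^{>0}(P,P)=0$. It is a {\it tilting generator} if it also generates the derived category.

The conjecture was verified in \cite{ABM} for resolutions of Slodowy slices, using the modular localization theorem \cite{BMR}. The case of surfaces goes back to T.~Bridgeland \cite{Br}. We construct the variation for all $X$.

\begin{thm}\label{main}
For any conical symplectic resolution there are an arrangement and tilting generators $P_\al$ on $X$, indexed by its alcoves, such that the hearts
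$$\cH_\al=\{M\in\cC\mid \Ext^i(P_\al,M)=0\ \mbox{ for } i\ne0\}$$
have the following properties.
\begin{itemize}
\item[(a)] If $0\ne M\in\cH_\al$, then $Z_M>0$ on $\al$.
\item[(b)] Let $\al$ be above $\al'$, with common wall $H$. Let $\cC_k$ be the triangulated subcategory generated by the $M\in\cH_\al$ for which $Z_M$ vanishes along $H$ to order $\ge k$. Then $\cH_{\al'}$ defines the same subcategories, both $t$-structures descend to $\cC_k/\cC_{k+1}$, and in this quotient $\cH_{\al'}=\cH_\al[k]$.
\item[(c)] $\cH_{\al+\mu}=\cH_\al\otimes\mu^{-1}$ for $\mu\in\Pic X$.
\end{itemize}
\end{thm}

Up to a convention on which side of a wall is positive, (a) and (b) are the axioms of \cite{ABM}.

We use the method of A.~Belov-Kanel and M.~Kontsevich \cite{BKK}, found independently by Y.~Tsuchimoto \cite{Ts}. Modulo $p$ the Weyl algebra is an Azumaya algebra over its center, and the degrees of the relevant elements stay bounded as $p$ grows. In our situation the first fact makes certain Euler characteristics divisible by a high power of $p$, and the second bounds them. Together they produce the walls. In Section 3 we attach to each $\lambda\in\Pic X$ an Azumaya algebra $\cA_\lambda$ on the reduction of $X$, glued from Weyl algebras, and in Section 4 we prove the following.

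\begin{thm}\label{loc}
There are an arrangement and a constant $N_1$ with the following property for all large $p$. If every $\alpha(\lambda)$ is at distance $>N_1$ from $p\Z$, then $R\Gamma$ identifies the bounded derived categories of coherent $\cA_\lambda$-modules and of finitely generated $\Gamma(\cA_\lambda)$-modules. For such $\lambda$ the Morita class of $\Gamma(\cA_\lambda)$ depends only on the alcove of $\lambda/p$.
\end{thm}

For integral parameters, this proves the conjecture, recalled in \cite{Bo}, that modular derived localization holds away from a system of hyperplanes.

\begin{remark}
Quantizations of this kind are due to R.~Bezrukavnikov and D.~Kaledin \cite{BK}. Kaledin \cite{K2} used them to construct tilting generators on general symplectic resolutions, without an alcove structure. Since \cite{L3} reports gaps in that construction, we prove what we need from it. I.~Losev \cite{L1} proved perversity of wall-crossing functors for quantizations in characteristic zero, and studied modular alcoves under additional hypotheses \cite{L2}. For Lie algebras, the growth in $p$ of dimensions of simple modules is studied in \cite{BL}. For many Hamiltonian reductions, tilting bundles indexed by alcoves are given in \cite{HLS}.
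\end{remark}

\begin{remark}
Bezrukavnikov and Okounkov also predict an action of the fundamental group of the complexified complement of the walls, and its relation to the quantum connection. We do not prove that part of their conjecture.
\end{remark}

\section{A reformulation in finite characteristic}

We use the following standard facts. Nef line bundles on $X$ have no higher cohomology. The group $\Pic X$, which we usually write additively, is a lattice, and the nef cone is spanned by finitely many globally generated bundles. The map $\pi$ is semismall, that is, $\dim X\times_YX=2n$ (see \cite{K1}). Contraction with the Euler vector field gives a $1$-form $\theta$ of weight $\ell$ with $d\theta=\omega$.

Fix $\Gm$-equivariant structures on a basis of $\Pic X$, hence on all line bundles, and fix a very ample $L$. Choose a model $X_R$ over a finitely generated ring $R\subset\C$ which is smooth over $\Z$. Localizing $R$, we may assume that every geometric fibre is connected and symplectic, that $\pi$ is birational and semismall on it, that the generators of the nef cone stay globally generated, and that $H^{>0}(L^j)=0$ for all $j\ge0$. We shall enlarge $R$ finitely many times.

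A {\it reduction} is a homomorphism $R\to\F_p$ with $p>2$. Reductions exist for arbitrarily large $p$. We write $X_p$ for the fibre over $\F=\overline{\F}_p$, and $F:X_p\to X_p$ for the $\F$-linear Frobenius map. Let $\widehat X_p$ be the base change of $X_p$ to the completed local ring of $Y_p$ at $0$.

The Chern character grades the rational Grothendieck ring. Let $\sigma$ be the class with Chern character $\sqrt{\td}$. It has only even components, since the tangent bundle is self-dual. For a complex $M$ supported over $0$, in any characteristic, put
$$v_M(\xi)=\chi(M\cdot\xi/\sigma),\qquad Z_M(x)=v_M(e^x).$$

\begin{lmm}\label{lift}
A tilting generator on $\widehat X_p$ lifts to an equivariant tilting generator $P$ on $X$. The direct summands of $P$ span $K_0(X)$.
\end{lmm}

{\bf Proof}: Let $W$ be the ring of Witt vectors of $\F$. Lift the reduction to $R\to W$, sending \'etale coordinates to algebraically independent elements. This map is injective, and we can embed $W$ in $\C$ over $R$. Let $\Lambda$ be the completion of $W[Y]$ along the zero section.

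By rigidity and Grothendieck's existence theorem, the bundle and its summands lift to rigid bundles on $X_\Lambda$. Call the lift $P$. The cones of the maps $P\otimes^{\mathbb L}_{\End P}\RHom(P,L^j)\to L^j$ vanish modulo $p$, so they vanish by Nakayama's lemma. Thus $P$ is a tilting generator, and so is its pullback to the completion of the complex variety.

Since $\Ext^1(P,P)=0$, the Euler vector field lifts to $P$. It then acts on $\bigoplus_{j\ge0}\Gamma(P\otimes L^j)$, preserving the adic filtration. Take the sum of the generalized eigenspaces and shift the eigenvalues in each class modulo $\Z$ to integers. We get a finitely generated graded module, hence an equivariant sheaf on $X$ with completion $P$ (compare \cite[Theorem 1.8]{K2}). It is locally free, rigid and generating, because every non-empty invariant closed subset of $Y$ contains $0$.

Finally, $K_0(X)$ is spanned by equivariant sheaves. The corresponding complexes of graded $\End(P)$-modules have finite graded projective resolutions, and the graded Krull--Schmidt theorem gives the last claim. $\Box$

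\medskip
A tilting generator $P_\al$ on $\widehat X_p$ defines a heart $\cH_\al$ of finite length, as in Theorem \ref{main}. Each simple object $M\in\cH_\al$ corresponds to an indecomposable summand $P_M$ of $P_\al$. The object $M$ occurs in the $i$-th cohomology of a complex $N$ exactly when $\Ext^i(P_M,N)\ne0$. When a wall $H$ is fixed, $\ord M$ denotes the order of vanishing of $Z_M$ along $H$.

\begin{prop}\label{reform}
Suppose that for one reduction we have an arrangement and tilting generators $P_\al$ on $\widehat X_p$, with $P_{\al+\mu}=P_\al\otimes\mu^{-1}$, such that:
\begin{itemize}
\item[(A)] $Z_M>0$ on $\al$ for every simple $M\in\cH_\al$.
\item[(B)] Let $\al$ be above $\al'$, and let $M\in\cH_\al$ and $M'\in\cH_{\al'}$ be simple. If $M'$ occurs in the $i$-th cohomology of $M$, then $\ord M'\ge\ord M$, and equality implies $i=\ord M$. If $M$ occurs in the cohomology of $M'$, then $\ord M\ge\ord M'$.
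\end{itemize}
Then Theorem \ref{main} holds for $X$.
\end{prop}

{\bf Proof}: Lift the $P_\al$ by Lemma \ref{lift}. Property (c) is clear. A simple object $N\in\cH_\al$ over $\C$ is a simple representation of a finite $W$-algebra, namely the restriction of $\End(P_\al)$ to the zero section. So it has a stable lattice over a finite extension $W'$ of the valuation ring $W$. The lattice gives a family of complexes with generic fibre $N$, whose special fibre $N_0$ lies in the heart. Applying $\RHom(G,-)$ for a bundle $G$, we get a perfect complex over $W'$. Hence $Z_N=Z_{N_0}$, and $\Ext^i(G,N)\ne0$ implies $\Ext^i(G,N_0)\ne0$. This proves (a). By positivity, $\ord N$ is the least order of a constituent of $N_0$.

Let a simple $N'\in\cH_{\al'}$ occur in the $i$-th cohomology of $N$. Take a constituent $M'$ of $N'_0$ with $\ord M'=\ord N'$. Then $\Hom(P_{M'},N')\ne0$, so $\Ext^i(P_{M'},N)\ne0$. Therefore $\Ext^i(P_{M'},M)\ne0$ for some constituent $M$ of $N_0$, and
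$$\ord N'=\ord M'\ge\ord M\ge\ord N.$$
Equality forces $i=\ord N$. The other half of (B) passes to $\C$ in the same way.

It follows that the two hearts define the same $\cC_k$. For each heart, $\cC_k$ consists of the complexes with cohomology in a Serre subcategory, so both $t$-structures descend to $\cC_k/\cC_{k+1}$. There $\cH_\al[k]\subset\cH_{\al'}$ by (B), and nested hearts of bounded $t$-structures coincide. $\Box$

\section{Sheaves of Weyl algebras}

\subsection{An Azumaya algebra on the reduction}

Let $D$ be the $\F[[h]]$-algebra generated by $y_1,\dots,y_{2n}$, where $[y_{n+i},y_i]=h$, all other pairs commute, and $y_i^p=0$. It is free of rank $p^{2n}$, and $D[h^{-1}]$ is the algebra of $p^n\times p^n$ matrices \cite[\S3.2]{BKK}. It has an anti-involution $\tau$ with $\tau(y_i)=y_i$ and $\tau(h)=-h$. The commutative algebra $D_0=D/hD$ carries the form $\theta_0=\sum y_{n+i}\,dy_i$. In the next lemma we extend scalars to a commutative $\F$-algebra $C$ and work locally on its spectrum.

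\begin{lmm}\label{local}
\begin{itemize}
\item[(i)] A $1$-form on $D_0$ with non-degenerate differential is taken by some automorphism to $\theta_0$ plus an exact form.
\item[(ii)] An automorphism of $D_0$ preserving $\theta_0$ modulo exact forms lifts to an automorphism of $D$ commuting with $\tau$.
\item[(iii)] Let $j\ge1$. The leading terms $\xi$ of automorphisms $1+h^j\xi+\cdots$ commuting with $\tau$ are zero for odd $j$. For even $j$ they are exactly the derivations $\{f,\cdot\}$, $f\in D_0/C$.
\end{itemize}
\end{lmm}

{\bf Proof}: (i) Give $y_i$ and $dy_i$ degree $1$. A linear substitution settles degrees $\le2$. If the first error $\beta$ has degree $\ge3$, choose a vector field $\xi$ with $\iota_\xi d\theta_0=-\beta$. By Cartan's formula, the substitution $y_i\mapsto y_i+\xi(y_i)$ removes $\beta$ up to exact forms and terms of higher degree. The process terminates.

(ii) Translations $y_i\mapsto y_i+c_i$ with $c_i^p=0$ lift, so we may assume that the automorphism fixes the origin. Its graph $\Gamma$ has a Lagrangian tangent space. Choose linear Darboux generators $q_i,r_i$ of $D\otimes D^{op}$ in which this space is $r=0$. They still satisfy $q_i^p=r_i^p=0$. Then $\OO_\Gamma=C[q]/(q_i^p)$, and the hypothesis says that $r_i=\partial_iS$ on $\Gamma$ for some $S\in\OO_\Gamma$.

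The operators $q_i$ and $h\partial_i+\partial_iS$ make $\OO_\Gamma[[h]]$ a $D$-bimodule, since
$$(h\partial_i+\partial_iS)^p=(\partial_iS)^p+h^{p-1}\partial_i^pS=0.$$
By Nakayama's lemma it is freely generated by $1$ on each side. This gives a lift $\phi$. The group of automorphisms trivial modulo $h$ is uniquely $2$-divisible, and $\phi(\phi^{-1}\tau\phi\tau)^{1/2}$ commutes with $\tau$.

(iii) The odd case is immediate. Let $j\ge2$ be even. The derivation $\xi$ preserves the bracket, so $\iota_\xi d\theta_0=\sum b_i\,dy_i$ is closed. By Jacobson's formula, the coefficient of $h^{j+p-1}$ in $(y_i+h^j\xi(y_i)+\cdots)^p=0$ is $\{y_i,\cdot\}^{p-1}\xi(y_i)$. Hence $\partial_i^{p-1}b_i=0$ for all $i$. The first de Rham cohomology of $D_0$ is free on the forms $y_i^{p-1}dy_i$, so our form is exact and $\xi=\{f,\cdot\}$. Conversely, lift $f$ to a $\tau$-invariant element and conjugate by $(1+h^{j-1}f/2)(1-h^{j-1}f/2)^{-1}$. $\Box$

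\medskip
Let $\Gm$ act on the target of $F$ through the $p$-th power, and on the coordinate $h$ of ${\mathbb A}^1$ with weight $\ell$. It contracts $Y_p\times{\mathbb A}^1$ to a point. So an equivariant coherent sheaf on $X_p\times{\mathbb A}^1$ is the same as a compatible system of such sheaves modulo the powers of $h$, and it vanishes if it vanishes at $h=0$. The following is a variant of the construction in \cite{BK}.

\begin{prop}\label{quant}
There is an equivariant vector bundle of algebras $\OO_h$ on $X_p\times{\mathbb A}^1$ with $\OO_h/h=F_*\OO$. It is Azumaya over $h\ne0$ and has an anti-involution covering $h\mapsto-h$.
\end{prop}

{\bf Proof}: Let $G_0$ be the group of automorphisms in Lemma \ref{local}(ii). Let $G_j$ be the image, as a sheaf in the flat topology, of the group of their $\tau$-equivariant lifts in the automorphisms of $D/h^{j+1}$. The pullback of $F_*\OO$ along $F$ is locally isomorphic to $D_0$. So by (i) the pair consisting of $F_*\OO$ and the class of $\theta$ modulo exact forms defines a $G_0$-torsor on $X_p$. It is equivariant if $y_1,\dots,y_n$ have weight $0$ and the other generators have weight $\ell$.

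By (ii) and (iii), $G_j\to G_{j-1}$ is surjective with kernel $0$ or $D_0/C$. The obstruction to lifting the torsor equivariantly therefore lies in a weight space of $H^2(X_p,F_*\OO/\OO)=0$. Twisting the algebras $D/h^{j+1}$ by the lifts, we obtain $\OO_h$ and its anti-involution. A power of $h$ kills the cokernel of $D\otimes D^{op}\to\End D$. By Nakayama's lemma the same holds for $\OO_h$. $\Box$

\medskip
Let $\cA$ be the fibre of $\OO_h$ at $h=1$. The fibre at $h=-1$ is $\cA^{op}$.

\begin{lmm}\label{split}
\begin{itemize}
\item[(i)] On $\widehat X_p$ we have $\cA=\sEnd(E_0)$, where $E_0\simeq E_0^\vee$ has rank $p^n$.
\item[(ii)] Over any algebraically closed extension of $\F$, a coherent $\cA\boxtimes\cA^{op}$-module with proper support of dimension $\le1$ has Euler characteristic divisible by $p^{2n}$.
\end{itemize}
\end{lmm}

{\bf Proof}: (i) The fibres $\cA_{(t)}$ of $\OO_h$ at $t\ne0$ have no higher cohomology, so $H^1(\cA_{(t)}/\OO)=0$. Thus the family is trivial over the completion of $Y_p\times\Gm$ at $(0,t)$. By Artin approximation it is trivial over an \'etale neighbourhood. So $\cA_{(t)}\simeq\cA_{(t')}$ on $\widehat X_p$ for all but finitely many $t'$. Taking $t=\pm1$ gives $\cA\simeq\cA^{op}$ on $\widehat X_p$.

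The Brauer class is therefore killed by $2$ and by $p^n$, and $\cA=\sEnd(E)$ with $E^\vee\simeq E\otimes N$ for a line bundle $N$. Taking determinants shows that $N^{p^n}$ is a square, hence so is $N$. Twist $E$ by a square root of $N$.

(ii) On a smooth projective curve mapping to $X_p$, the algebra $\cA_{(t)}$ splits by Tsen's theorem. The degree of a splitting bundle modulo $p^n$ is locally constant in $t$, and it changes sign between $t=1$ and $t=-1$. So it is zero. A splitting bundle of $\cA\boxtimes\cA^{op}$ on a curve then has rank and degree divisible by $p^{2n}$. The claim follows by Riemann--Roch and d\'evissage to smooth curves and points. $\Box$

\subsection{Quantized vector bundles}

A {\it quantization} of an equivariant bundle $G$ on $X_p$ is an equivariant coherent right $\OO_h$-module $G_h$ without $h$-torsion such that $G_h/h=F_*G$. By deformation theory, a rigid bundle has a quantization, unique up to isomorphism. Maps $G\to G'$ lift to any given quantizations if $\Ext^1(G,G')=0$.

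Let $\widetilde G$ be the fibre of $G_h$ at $h=1$, and put $E(G)=\widetilde G\otimes_\cA E_0$. For $\lambda\in\Pic X$ put
$$\cA_\lambda=\sEnd_\cA(\widetilde\lambda),\qquad A_\lambda=\Gamma(\cA_\lambda),\qquad E_\lambda=E(\lambda).$$
The sheaf $\cA_\lambda$ has no higher cohomology, and it equals $\sEnd(E_\lambda)$ on $\widehat X_p$. The algebra $A_\lambda$ is filtered, with $\gr A_\lambda=\F[Y]$. By uniqueness, $\widetilde{\lambda+p\mu}\simeq\widetilde\lambda\otimes\mu$.

Let $\psi$ multiply classes of degree $j$ by $p^{-j}$, and let $G$ be defined over $\F_p$. Homotopy invariance and Riemann--Roch for $F$ give $[\widetilde G]=[F_*G]=p^{2n}\psi(G\sigma^2)/\sigma^2$. Since $[E_0]^2=[\cA]$ and $[E(G)][E_0]=[\widetilde G]$, we get
\begin{equation}\label{chi}
[E(G)]=p^n\psi(G\sigma)/\sigma,\qquad \chi(E(G)\otimes M)=p^n\,v_M(\psi(G\sigma)).
\end{equation}

\begin{lmm}\label{res}
\begin{itemize}
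\item[(i)] Let $G$ be a rigid equivariant bundle on $X_R$, and let $e_0\ge0$. There is an equivariant exact sequence with locally free images
$$0\to G\to(L^{e_1})^{\oplus r_1}\to(L^{e_2})^{\oplus r_2}\to\cdots,\qquad e_0<e_1<e_2<\cdots,$$
whose twist by any $\lambda$ lifts, for every reduction, to an exact sequence of quantizations. The summands may carry shifts of the grading.
\item[(ii)] There are positive integers $e_j,r_j$, $1\le j\le2n+1$, with the following property. For all reductions, all $\lambda$ and all $N\ge1$, the module $\widetilde\lambda$ is a direct summand, in the derived category, of a complex with terms $\widetilde{\lambda+e_jNL}^{\,\oplus r_j}$.
\end{itemize}
\end{lmm}

{\bf Proof}: (i) Any bundle $K$ is a subbundle of some $(L^e)^{\oplus r}$ with $\Ext^{>0}(K,L^e)=0$. This embedding, twisted by $\lambda$, lifts to any quantization of $K\otimes\lambda$. The cokernel of the lift quantizes the cokernel, and we repeat.

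(ii) Take homogeneous sections $s_0,\dots,s_d$ generating $L$, and let $f_N:X\to{\mathbb P}^d$ be given by the $s_i^N$. Build a torus-equivariant sequence as in (i) for the structure sheaf of ${\mathbb P}^d_\Z$. At each step take $e$ so large that $K^\vee(e)$ has a finite left resolution by sums of bundles $\OO(a)$ with $a\ge0$. Then $f_N^*(K^\vee(e))$ has no higher cohomology for any $N$, so the pullback of the sequence lifts. Cut it after $2n+1$ terms. The resulting extension splits, because $\Ext_\cA^{2n+1}$ vanishes between locally projective modules. $\Box$

\section{The proof of Theorem \ref{loc}}

It is convenient to work modulo an infinitely large prime. Given a sequence of reductions with $p\to\infty$, choose a non-principal ultrafilter on it. Limits and the words ``almost all'' refer to this ultrafilter. Let $\K$ be the ultraproduct of the fields. Ultraproducts of graded spaces are taken degree by degree. A coherent sheaf or a map on $X_\K$ has models on $X_p$ for almost all $p$. Exactness, dimensions of supports and Hilbert series of cohomology are the same for almost all models, by constructibility.

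For a module $N$ of dimension $\le e$ with a good filtration, put
$$\deg_eN=\lim_{d\to\infty}e!\,d^{-e}\dim N_{\le d}\,.$$
This number is additive in exact sequences and equals $\deg_e\gr N$. Its denominator is bounded in terms of the weights of generators of $\C[Y]$. In the commutative case it is the sum, over the $e$-dimensional components of the support, of the degree of the component times the generic length.

Fix a finite symmetric set $\Xi\ni L$ generating $\Pic X$. We may assume that the cohomology of these bundles is flat over $R$. Call $\lambda$ {\it $N$-good} if, for each $\nu\in\Xi$, the endomorphism $h^N$ of $\lambda_h$ is a sum of compositions of homogeneous maps $\lambda_h\to(\lambda+\nu)_h\to\lambda_h$. The degrees of such maps are bounded below independently of $p$ and $\lambda$, so they are also bounded above in terms of $N$.

\begin{prop}\label{walls}
There are $N$ and finitely many pairs $(\alpha,c)$, with $c\in\Z$ and $\alpha:\Pic X\to\Z$ positive on the ample cone, such that for large $p$ every $\lambda$ which is not $N$-good satisfies one of the congruences $\alpha(\lambda)\equiv c\pmod p$.
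\end{prop}

The congruence is a modular counterpart of the Chern class condition for quantizing a sheaf on a Lagrangian subvariety \cite{BGKP}.

\medskip
{\bf Proof}: There are countably many pairs $(\alpha,c)$. So if the statement fails, we can find a sequence $\lambda=\lambda_p$ such that each congruence fails, and $N$-goodness fails for each $N$, for almost all $p$. We shall produce a congruence which holds.

{\it Step 1: a bimodule.} Let $\bA_h$ be the ultraproduct of the algebras $\End(\lambda_h)$, so that $\bA_h/h=\K[Y]$. For some $\nu\in\Xi$, the two-sided ideal $I$ spanned by compositions through $(\lambda+\nu)_h$ contains no power of $h$.

This ideal is not zero. Indeed, the long exact sequence of multiplication by $h$ gives
$$\dim\Hom(\lambda_h,(\lambda+\nu)_h)_d\ \ge\ \sum_{j\ge0}\left(\dim H^0(\nu)_{d-j\ell}-\dim H^1(\nu)_{d-j\ell}\right).$$
The module $H^0(\nu)$ has rank one and $H^1(\nu)$ is torsion, so the right side is positive for some $d$ independent of $p$. The same holds in the opposite direction. A composition of non-zero maps is non-zero, as one sees from their lowest terms in $h$.

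Let $T$ be $\bA_h/I$ modulo $h$-torsion. It is a non-zero bimodule, and $T/h$ is supported on a proper closed subset of the diagonal in $Y\times Y$.

{\it Step 2: a sheaf on $X\times X$.} Put $\cD=\sEnd(\lambda_h)\boxtimes\sEnd(\lambda_h)^{op}$, a sheaf of algebras on $X_p\times X_p\times{\mathbb A}^1$. For $j\ge0$ let $\cD(-j)$ be the left $\cD$-module quantizing $(L\boxtimes L)^{-j}$. The ultraproducts of $\Hom(\cD(-j),\cD(-i))$, for $j\ge i$, form a graded category $\bB$. Modulo $h$, modules over $\bB$ are graded modules over the section ring of $L\boxtimes L$. Hence finitely generated graded $\bB$-modules are noetherian.

A presentation of such a module $\bN$ gives, for almost all $p$, a map between sums of the $\cD(-j)$. Let $\cN_p$ be its cokernel. If $\bN$ has no $h$-torsion, a projective resolution of $\bN$ stays exact modulo $h$. Then the models of its first two differentials are exact modulo $h$, and hence exact. So $\cN_p$ has no $h$-torsion, and $\cN_p/h$ is the Frobenius image of the model of the sheaf associated with $\bN/h$. The $h$-torsion of an arbitrary $\bN$ is killed by a power of $h$. Consequently $\bN\mapsto(\cN_p|_{h=1})$ is an exact functor.

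Take a graded free resolution of the bimodule $T$, with terms of finite rank, and extend scalars to $\bB$. Let $\bN_j$ be the $j$-th homology modulo $h$-torsion. Then $\bN_j/h$ is supported over the support of $T/h$. Suppose the sheaves at $h=1$ attached to the $\bN_j$ vanish for all $j\le4n+1$. Since $\cD$ has no higher cohomology, the first differential of the resolution is then surjective on global sections at $h=1$. But its cokernel is the model of $T$, which is non-zero and, by the argument above, has no $h$-torsion. This is a contradiction.

So for some $j$ we obtain a non-zero sheaf $\cS$ on $X_\K\times X_\K$, associated with $\bN_j/h$, and modules $\cN$ over $\cD|_{h=1}$ which degenerate to $F_*\cS_p$. The support of $\cS$ lies in $X\times_YX$, and its image in $Y$ has dimension $e<2n$.

{\it Step 3: divisibility.} For $\mu=(\mu_1,\mu_2)\in\Pic X\times\Pic X$ put
$$f(\mu)=\sum_i(-1)^i\deg_eH^i(\cS\otimes\mu).$$
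This is a positive combination of Euler characteristics on the fibres over the generic points of the $e$-dimensional components of the image. So $f$ is a polynomial with rational coefficients. Its degree $k\le2n-e$ is the largest dimension of these fibres. Being determined by finitely many values, $f$ is the same for almost all models.

Twisting $\cN$ on both sides by quantized line bundles gives a module $\cN(\mu)$ over $\cA_{\lambda+\mu_1}\boxtimes\cA_{\lambda-\mu_2}^{op}$, which degenerates to $F_*(\cS_p\otimes\mu)$. Since $F_*$ multiplies $\deg_e$ by $p^e$,
\begin{equation}\label{deg}
p^ef(\mu)=\sum_\eta\deg_e(\overline\eta)\,\chi_\eta(\cN(\mu)).
\end{equation}
Here $\eta$ runs over the generic points of the $e$-dimensional components of the image of the support of $\cN$, and $\chi_\eta$ is the alternating sum of the lengths of cohomology at $\eta$. By d\'evissage, $\chi_\eta$ is an Euler characteristic of modules over the Azumaya algebra on the geometric fibre.

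Let $\nabla_1,\nabla_2$ be the difference operators with steps $(pL,0)$ and $(0,pL)$. These steps tensor $\cN(\mu)$ with ordinary line bundles. Taking $\mu=jp(L,L)$ in (\ref{deg}) shows that the fibres of $\cN$ over the points $\eta$ have dimension $\le k$. Each $\nabla_i$ lowers the dimension of support by one in the Grothendieck group. Modules with finite support have length divisible by $p^{2n}$. Applying $(\nabla_1+\nabla_2)^k$ to (\ref{deg}), we find that $p^{e+k}$ times a fixed non-zero rational number is divisible by $p^{2n}$. Hence
$$k=2n-e>0.$$
By semismallness it follows that $k=2b$, and that the $k$-dimensional components of the geometric fibres of $\cS$ are products of two $b$-dimensional varieties.

Let $\partial_1,\partial_2$ be the derivatives along $(L,0)$ and $(0,L)$. We conclude that
$$g:=\partial_1^{b-1}\partial_2^{b}f=\alpha(\mu_1)+c,$$
where $\alpha$ is a positive rational combination of classes of curves and $c\in\Q$. Moreover $\nabla_1^{b-1}\nabla_2^bf=p^{k-1}(g+pc')$ for a fixed $c'\in\Q$.

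Now apply $\nabla_1^{b-1}\nabla_2^b$ to (\ref{deg}) at $\mu=(-\lambda,\lambda)$. The right side becomes a combination of Euler characteristics of $\cA\boxtimes\cA^{op}$-modules with support of dimension $\le1$. By Lemma \ref{split}(ii) it is divisible by $p^{2n}$. The left side is $p^{2n-1}(c-\alpha(\lambda)+pc')$. After clearing denominators we get $\alpha(\lambda)\equiv c\pmod p$ for almost all $p$, a contradiction. $\Box$

\medskip
Take the arrangement formed by these $\alpha$, adding forms if necessary so that the alcoves are bounded. Call $\lambda$ {\it deep} if every $\alpha(\lambda)$ is at distance $>N_1$ from $p\Z$. For $N_1$ large, two deep points of one dilated alcove $p\al$ are joined by a path of $N$-good points with steps in $\Xi$: follow the segment between them within a bounded distance. So the modules $\widetilde\lambda$, for deep $\lambda\in p\al$, are direct summands of sums of copies of one another. This proves the claim about Morita classes.

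Increase $N_1$ so that the same applies to $\lambda+jL$ for $0\le j\le\max e_i$, with $e_i$ from Lemma \ref{res}(ii). That lemma with $N=1$ then shows, by induction, that every $\widetilde{\lambda-jL}$, $j\ge0$, lies in the thick subcategory generated by $\widetilde\lambda$. Among these are the modules $\widetilde\lambda\otimes L^{-j}$, which generate the derived category of $\cA$-modules. So $\widetilde\lambda$ is a generator without higher self-extensions, and Theorem \ref{loc} follows. $\Box$

\section{The proof of Theorem \ref{main}}

For each alcove $\al$ put $P_\al=E_\lambda^\vee$, where the deep points $\lambda\in p\al$ are chosen periodically. These are tilting generators on $\widehat X_p$. For any deep $\lambda\in p\al$, the heart $\cH_\al$ consists of the $M$ with $R\Gamma(E_\lambda\otimes M)$ in degree zero. We shall check (A) and (B) of Proposition \ref{reform} for large $p$.

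By Lemma \ref{lift}, the graded ring $K=K_0(X)\otimes\R=\bigoplus K^j$ is spanned by finitely many rigid equivariant bundles. Enlarge $R$ so that these bundles, and the relations expressing products, Adams operations, line bundles and $\sigma$ in terms of them, are defined over $R$. Then each $v_M$ is a linear form on the fixed space $K$.

\begin{lmm}\label{finite}
For a fixed alcove $\al$, only finitely many forms $v_M$ arise from simple objects $M\in\cH_\al$ as the reduction varies, $p$ being large.
\end{lmm}

{\bf Proof}: Let $t(\mu)$ be the total dimension of $H^*(E_\mu\otimes M)$. For deep $\mu\in p\al$ it is the multiplicity of $P_M$ in $E_\mu^\vee$, so $t(\mu)\le p^n$. Choose $\lambda$ such that the points $\lambda+jL$, $0\le j\le\varepsilon p$, are deep in $p\al$, with $\varepsilon>0$ independent of $p$. Lemma \ref{res}(ii) gives
$$t(\mu)\le\sum_jr_j\,t(\mu+e_jNL).$$
Take $N=\lfloor\varepsilon p/\max e_j\rfloor$. Each use of this inequality extends the segment on which $t$ is controlled by $N$ steps in the direction $-L$, at the cost of a constant factor. So for each $j\ge0$ the total cohomology of $E_\lambda\otimes L^{-j}\otimes M$ has dimension $O(p^n)$.

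A fixed bundle $G$ is a direct summand of a truncated resolution by sums of the $L^{-j}$. Hence $\chi(E_\lambda\otimes G\otimes M)=O(p^n)$. By (\ref{chi}), the numbers $v_M(Ge^{\lambda/p}\psi(\sigma))$ are bounded, and therefore $v_M$ is bounded. It also lies in a lattice, because $v_M(G\sigma)\in\Z$. $\Box$

\medskip
There are finitely many alcoves modulo $\Pic X$. So if (A) or (B) fails for arbitrarily large $p$, it fails along a sequence in which the alcoves and the forms $v_M,v_{M'}$ are constant. We now study such a sequence of simple objects $M_p\in\cH_\al$, with $v_{M_p}=v$.

Let $x$ be a point of $\al$, or an interior point of a facet across which $\al$ is the upper alcove. Choose deep $\lambda_p\in p\al$ such that $\lambda_p-px$ is bounded, with limit $u$. For each $j\ge0$, the point $\lambda_p+jL$ is deep in $p\al$ for almost all $p$. The space $U_p=\Gamma(E_{\lambda_p}\otimes M_p)$ is a simple finite-dimensional $A_{\lambda_p}$-module. For a rigid equivariant bundle $G$ on $X_R$ put
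$$\beta^i(G)=\lim\frac{\dim H^i(E(G\otimes\lambda_p)\otimes M_p)}{\dim U_p}\,.$$

\begin{prop}\label{table}
There is an integer $k\ge0$ with the following properties.
\begin{itemize}
\item[(i)] The numbers $\beta^i(G)$ are finite, and vanish unless $0\le i\le k$. Moreover $\beta^i(L^{-T})=O(T^i)$ as $T\to\infty$.
\item[(ii)] We have $\sum(-1)^i\beta^i(G)=m(G)$, where $m$ is a linear form on $K$ which vanishes on $K^j$ for $j>k$ and is positive on $c_1(L)^k$.
\end{itemize}
\end{prop}

{\bf Proof}: Let $\bB_j$ be the ultraproduct of $\Hom((\lambda_p)_h,(\lambda_p+jL)_h)$, specialized at $h=1$, and put $\bA=\bB_0$. These spaces are filtered, and $\gr\bB_j=S_j:=\Gamma(X_\K,L^j)$. In particular $\bA$ is noetherian. It acts on the ultraproduct $\mathbf U$ of the $U_p$. Let $Q$ be the annihilator, and put $\overline A=\bA/Q$.

Let $J=\sum a_i\bA$ be a two-sided ideal not contained in $Q$. Then $\sum a_iU_p$ is non-zero and stable under a set of generators of $A_{\lambda_p}$, for almost all $p$. So $J\mathbf U=\mathbf U$. In particular $Q$ is prime. Let $e$ be the dimension of $\gr\overline A$.

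For a finitely generated right $\overline A$-module $N$, let a presentation matrix act on the spaces $U_p$. Define $\rho(N)$ as the limit of the dimension of the cokernel divided by $\dim U_p$. It does not depend on the presentation. The proof of the next lemma uses an argument of J.~T.~Stafford \cite{St}; for simple rings compare \cite{JL}.

\begin{lmm}\label{rank}
$\rho(N)=\deg_eN/\deg_e\overline A$.
\end{lmm}

{\bf Proof}: The function $\rho$ is additive on direct sums, subadditive in extensions, and does not increase on passing to quotients. It vanishes on unfaithful modules, since $J\mathbf U=\mathbf U$.

We first show that $\rho(N)=0$ if $N$ is torsion. By noetherian induction, assume that $\rho$ vanishes on proper quotients of $N$, and that $N$ is faithful. Annihilators of elements of $N$ are essential right ideals. So we can choose $z_1,z_2,\ldots\in N$ such that $z_i$ is not killed by the common annihilator of $z_1,\dots,z_{i-1}$. Then $N^{\oplus s}/(z_1,\dots,z_s)\overline A$ is filtered by proper quotients of $N$. Hence $s\rho(N)\le1$ for every $s$, and $\rho(N)=0$.

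Both sides of the formula are therefore unchanged when we divide $N$ by its torsion. If $N$ is torsion-free, Goldie's theorem shows that some $N^{\oplus s}$ contains a free module and is contained in a free module of the same rank, with torsion quotients. Both sides then equal this rank divided by $s$. $\Box$

\medskip
The sum $\bigoplus_j\gr(\bB_jQ)$ is an ideal in $\bigoplus_jS_j$. Let $\Phi\subset X_\K$ be the subscheme it defines. Choose $e_0$ such that for $j>e_0$ we have $\gr(\bB_j/\bB_jQ)=\Gamma(\Phi,L^j)$ and $H^{>0}(\Phi,L^j)=0$. Apply Lemma \ref{res}(i) to $G$. The lifted sequences give a complex
$$C^\bullet=(\bB_{e_1}^{\oplus r_1}\to\bB_{e_2}^{\oplus r_2}\to\cdots)$$
of right $\bA$-modules, starting in degree zero.

The points $\lambda_p+jL$ are $N$-good with one fixed $N$. So each $\bB_j$ is a finitely generated projective module, given by an idempotent matrix whose image on $U_p$ is $\Gamma(E_{\lambda_p+jL}\otimes M_p)$. The complexes $E_{\lambda_p+jL}\otimes M_p$ have no other cohomology. Thus the model of $C^\bullet$, tensored with $U_p$, computes $H^i(E(G\otimes\lambda_p)\otimes M_p)$ in each fixed degree. The size of a cohomology group is determined by the sizes of the terms and of the cokernels of the differentials. Lemma \ref{rank} therefore gives
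$$\beta^i(G)=\deg_eH^i(C^\bullet\otimes\overline A)/\deg_e\overline A.$$

The associated graded complex of $C^\bullet\otimes\overline A$ computes $H^i(\Phi,G)$. By the spectral sequence of a filtered complex,
$$\beta^i(G)\le\deg_eH^i(\Phi,G)/\deg_e\overline A,$$
and the alternating sums of the two sides are equal. The right side is a fixed positive combination of the lengths of $H^i(\Phi_\eta,G)$. Here $\eta$ runs over the generic points of the $e$-dimensional components of the spectrum of $\gr\overline A$, and $\Phi_\eta$ is projective over the Artinian local ring at $\eta$. Some $\Phi_\eta$ is non-empty, since $\beta^0(\OO)=1$. Let $k=\max\dim\Phi_\eta$.

Now (ii) follows from Riemann--Roch, and the vanishing in (i) is Grothendieck's theorem. For the growth in (i), d\'evissage reduces us to a coherent sheaf $\cS$ on ${\mathbb P}^d$ over a field. For large $T$, the space $H^i(\cS(-T))$ is dual to the sections of ${\mathcal E}xt^{d-i}(\cS,\omega_{{\mathbb P}^d})(T)$, and this sheaf has support of dimension $\le i$. $\Box$

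\medskip
Put $w(\xi)=v(e^x\xi)$, and let $w_j$ be the composition of $w$ with the projection to $K^j$.

\begin{lmm}\label{order}
We have $w_j=0$ for $j<k$, and $w(c_1(L)^k)>0$. In particular $Z_{M_p}$ has multiplicity exactly $k$ at $x$. Moreover
\begin{equation}\label{lim}
\lim p^{k-n}\chi(E(G\otimes\lambda_p)\otimes M_p)=w_k(Ge^u\sigma),
\end{equation}
and $\delta=\lim p^{k-n}\dim U_p$ is finite and positive.
\end{lmm}

{\bf Proof}: By (\ref{chi}), the Euler characteristic in (\ref{lim}) equals
$$\sum_jp^{n-j}\,w_j(Ge^{\lambda_p-px}\sigma).$$
For $G=\OO$ it is $\dim U_p$, so $w\ne0$. Let $\kappa$ be minimal with $w_\kappa\ne0$.Then (\ref{lim}) holds with $\kappa$ in place of $k$, and the corresponding $\delta$ is finite. Since rigid bundles span $K$, Proposition \ref{table}(ii) gives
$$w_\kappa(\xi e^u\sigma)=\delta\,m(\xi)\qquad\mbox{for all }\xi\in K.$$
The left side vanishes on $K^j$ for $j>\kappa$, and equals $w_\kappa\ne0$ on $K^\kappa$. So $\delta>0$, $\kappa=k$, and $w_k=\delta m$ on $K^k$. The claim about multiplicity follows from the expansion $Z_{M_p}(x+z)=\sum_jw(z^j)/j!$. $\Box$

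\medskip
We can now check (A). Let $x\in\al$. For every fixed $T$ the points $\lambda_p-TL$ are deep in $p\al$, so $\beta^i(L^{-T})=0$ for $i>0$. Hence $m(L^{-T})=\beta^0(L^{-T})$, which is bounded by Proposition \ref{table}(i). It is also a polynomial of degree $k$ in $T$. So $k=0$, and $Z_{M_p}(x)=w(1)>0$.

For (B) we need a symmetry. All our arguments apply equally to $\OO_h^{op}$, for which the bundle attached to $-\lambda$ is $E_\lambda^\vee$. Serre duality $M\mapsto M^\vee[2n]$ identifies the heart of $\al$ for $\OO_h$ contravariantly with the heart of $-\al$ for $\OO_h^{op}$. It multiplies $v_M$ by $(-1)^j$ on $K^j$, and it exchanges upper and lower alcoves.

Let $\al$ be above $\al'$. Suppose that simple objects $M'_p\in\cH_{\al'}$, with constant form $v'$, occur in the $i$-th cohomology of $M_p$. Take $x$ general in the common facet, so that the multiplicities of the two central charges at $x$ are $k=\ord M_p$ and $k'=\ord M'_p$. Define $w'$ from $v'$ as before. By Lemma \ref{order} and the symmetry, $w'_j=0$ for $j<k'$, and $(-1)^{k'}w'(c_1(L)^{k'})>0$.

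For large fixed $T$, the points $\mu_p=\lambda_p-TL$ are deep in $p\al'$ for almost all $p$. By (\ref{chi}),
$$\lim p^{k'-n}\dim\Gamma(E_{\mu_p}\otimes M'_p)=w'_{k'}(e^{u-TL}\sigma).$$
The right side is a polynomial in $T$ of degree $k'$ with positive leading coefficient. Since $M'_p$ occurs in the $i$-th cohomology of $M_p$,
$$\dim\Gamma(E_{\mu_p}\otimes M'_p)\le\dim H^i(E_{\mu_p}\otimes M_p).$$
Finally, by Lemma \ref{order},
$$\lim p^{k-n}\dim H^i(E_{\mu_p}\otimes M_p)=\delta\,\beta^i(L^{-T})<\infty.$$

Comparing powers of $p$ gives $k'\ge k$. If $k'=k$, then $\beta^i(L^{-T})$ grows at least like $T^k$. By Proposition \ref{table}(i), this forces both $i\le k$ and $i\ge k$. The last assertion of (B) follows from the first by the symmetry.

Thus neither (A) nor (B) can fail along a sequence with $p\to\infty$. Both hold for all large $p$, and Proposition \ref{reform} gives Theorem \ref{main}. $\Box$

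\begin{remark}
The factor $\sqrt{\td}$ equals $1$ for Springer resolutions, but it is needed in general. For the zero section of $T^*{\mathbb P}^2$ the Hilbert polynomial $(x+1)(x+2)/2$ has two simple zeros, whereas $Z(x)=(x+3/2)^2/2$. The double zero accounts for the jump from $H^0$ to $H^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABM} R.~Anno, R.~Bezrukavnikov, I.~Mirkovi\'c, {\it Stability conditions for Slodowy slices and real variations of stability}, Mosc. Math. J. {\bf 15} (2015), 187--203.

\bibitem{BGKP} V.~Baranovsky, V.~Ginzburg, D.~Kaledin, J.~Pecharich, {\it Quantization of line bundles on Lagrangian subvarieties}, Selecta Math. {\bf 22} (2016), 1--25.

\bibitem{BKK} A.~Belov-Kanel, M.~Kontsevich, {\it The Jacobian Conjecture is stably equivalent to the Dixmier Conjecture}, Mosc. Math. J. {\bf 7} (2007), 209--218.

\bibitem{BK} R.~Bezrukavnikov, D.~Kaledin, {\it Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. {\bf 21} (2008), 409--438.

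\bibitem{BL} R.~Bezrukavnikov, I.~Losev, {\it On dimension growth of modular irreducible representations of semisimple Lie algebras}, in: Lie groups, geometry, and representation theory, Progr. Math. 326, Birkh\"auser, 2018.

\bibitem{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin, {\it Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. {\bf 167} (2008), 945--991.

\bibitem{Bo} D.~Boger, {\it Groups actions, and D equivalences of categories of coherent sheaves of symplectic resolutions}, arXiv:1512.05735.

\bibitem{Br} T.~Bridgeland, {\it Stability conditions and Kleinian singularities}, Int. Math. Res. Not. (2009), no. 21, 4142--4157.

\bibitem{HLS} D.~Halpern-Leistner, S.~Sam, {\it Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. {\bf 33} (2020), 735--773.

\bibitem{JL} A.~Jaikin-Zapirain, D.~L\'opez-\'Alvarez, {\it On the space of Sylvester matrix rank functions}, preprint, 2020.

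\bibitem{K1} D.~Kaledin, {\it Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. {\bf 600} (2006), 135--156.

\bibitem{K2} D.~Kaledin, {\it Derived equivalences by quantization}, Geom. Funct. Anal. {\bf 17} (2008), 1968--2004.

\bibitem{L1} I.~Losev, {\it Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities}, Pure Appl. Math. Q. {\bf 13} (2017), 247--289.

\bibitem{L2} I.~Losev, {\it On modular categories $\OO$ for quantized symplectic resolutions}, arXiv:1712.07726.

\bibitem{L3} I.~Losev, {\it Localization theorems for quantized symplectic resolutions}, arXiv:2103.11193.

\bibitem{St} J.~T.~Stafford, {\it Module structure of Weyl algebras}, J. London Math. Soc. {\bf 18} (1978), 429--442.

\bibitem{Ts} Y.~Tsuchimoto, {\it Endomorphisms of Weyl algebra and $p$-curvatures}, Osaka J. Math. {\bf 42} (2005), 435--452.

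\end{thebibliography}
\end{document}
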